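\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\renewcommand{\d}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\BB}{\mathbb B}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Almost everywhere existence of the Riemann curvature tensor on $\RCD(K,N)$ and Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

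\begin{document}
\maketitle

\begin{abstract}
We prove that an $\RCD(K,N)$ space has a Riemann curvature tensor at almost every point, in the classical sense of a Taylor expansion of the distance. On the ball of radius $r$ around such a point, the space agrees with a smooth weighted Riemannian manifold up to a mean error $o(r^3)$ in the distance and a relative error $o(r^2)$ in the measure.

For non-collapsed spaces, and so for all finite dimensional Alexandrov spaces, the estimate is uniform: the ball is at Gromov-Hausdorff distance $o(r^3)$ from the corresponding ball of the manifold.

We also show that this geometric curvature agrees with the analytic one defined through Sobolev calculus, and that it gives the second order expansion of the volume of balls.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The first order structure of an $\RCD(K,N)$ space $(\X,\sfd,\mm)$ can be described geometrically, through blow-ups, or analytically, through the tangent module. Gigli and Pasqualetto proved in \cite{GP} that the two descriptions agree almost everywhere, and compared this fact with Rademacher's theorem. Here we prove the corresponding second order statement, which plays the role of Alexandrov's theorem on convex functions.

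At second order the analytic side is available: Gigli defined the Ricci curvature as a measure \cite{G18} and the Riemann tensor as a distribution \cite{G19}. The geometric side is missing. Blow-ups do not see curvature, which on a smooth manifold first appears in the expansion
\begin{equation}\label{eq:riemann}
\sfd_g^2(\exp a,\exp b)=|a-b|^2-\tfrac13R(a,b,b,a)+O(r^5),\qquad |a|,|b|\le r.
\end{equation}
To read off the curvature one must therefore know the distances in a ball of radius $r$ with precision $o(r^3)$. It is not clear that any expansion this accurate should exist, since only a trace of the curvature is controlled, from one side, and singular points may be dense.

Our main result, Theorem \ref{thm:main}, is that it does. For $\mm$-a.e.\ $x\in\X$ there are a smooth weighted manifold $(\R^n,g,e^{-V}{\rm vol}_g)$ and a Lipschitz map $u$ from a neighbourhood of $x$ to $\R^n$, both independent of $r$, such that
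\[
\fint_{B_r(x)}\fint_{B_r(x)}\big|\sfd(y,z)-\sfd_g(u(y),u(z))\big|\,\d\mm(y)\,\d\mm(z)=o(r^3)
\]
and $u$ sends $\mm$ to $e^{-V}{\rm vol}_g$ up to a relative error $o(r^2)$ in total variation. The curvature tensor $R_x$ of $g$ at $u(x)$ does not depend on the choices made. It has the expected meaning:
\[
\mm(B_r(x))=e^{-V}\omega_nr^n\Big(1-\frac{{\rm Scal}+3\Delta V-3|\nabla V|^2}{6(n+2)}\,r^2+o(r^2)\Big),
\]
with the coefficients evaluated at $u(x)$ (Theorem \ref{thm:volume}). Moreover $R_x$ is the pointwise value of the distributional Riemann tensor in harmonic charts, and ${\rm Ric}+\Hess V$ is the density of the absolutely continuous part of the Ricci measure (Theorem \ref{thm:equiv}).

When the space is non-collapsed the averages can be removed. Theorem \ref{thm:uniform} states that
\[
\sfd_{\rm GH}\big(B_r(x),B_r^g(0)\big)=o(r^3)\qquad\text{for a.e.\ }x\in\X .
\]
This covers non-collapsed Ricci limits and finite dimensional Alexandrov spaces. On the latter, $R_x$ satisfies the lower sectional curvature bound.

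\bigskip

As far as we know, these statements are new already for Alexandrov spaces of dimension at least three and for Ricci limits. Pointwise curvature is classical for convex hypersurfaces \cite{Al}, and was studied on Alexandrov surfaces in \cite{Ma,AB}. In higher dimension Otsu-Shioya \cite{OS} and Perelman \cite{Pe} constructed a Riemannian metric on Alexandrov spaces, and Perelman showed that it is $BV$ and a.e.\ differentiable once. Honda \cite{Ho} obtained a Levi-Civita connection on Ricci limits. Curvature has otherwise been treated in weak form: see Lott \cite{Lo}, and Lebedeva-Petrunin \cite{LP} for smoothable Alexandrov spaces. For the volume of balls, the first order term, averaged over the centre, is the subject of \cite{KLP,BMS}.

\bigskip

We work in harmonic coordinates $u=(u_1,\dots,u_n)$, as in the smooth regularity theory of DeTurck-Kazdan \cite{DK}. By Bochner's inequality the functions $G^{ij}=\la\nabla u_i,\nabla u_j\ra$ have measure-valued Laplacian. In $\R^n$ such functions are twice differentiable a.e.\ in an integral sense, by the theory of singular integrals \cite{CZ,ABC}. In Section \ref{sec:functions} we prove the same on $\X$, using instead an obstacle problem in the spirit of partial balayage \cite{GS}. The Taylor polynomial of $G$ defines $g$, and Section \ref{sec:osc} turns the expansion of $G$ into expansions of the measure and of the distance. Section \ref{sec:equiv} compares the result with the analytic curvature.

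The uniform estimate of Section \ref{sec:nc} needs a further argument, because $G$ has to be controlled along every segment and not just along most of them. We derive from the contracted Bianchi identity an almost monotonicity formula for $\bD G$. Its remainder term, averaged over the centres on a segment, controls exactly the component of $G$ that measures the length of that segment.

Two limitations should be mentioned. The tensor $R_x$ is only measurable and does not see the singular part of the curvature. Also, we do not know whether the uniform estimate holds on collapsed spaces.

\section{Preliminaries}

Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $N<\infty$ and ${\rm supp}\,\mm=\X$, not reduced to a point. All arguments are local, and radii are understood to be small. We sum over repeated indices, denote by $\BB_r$ the ball of radius $r$ centred at $0\in\R^n$ and, once a point $x$ is fixed, write
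\[
\|f\|_r:=\fint_{B_r(x)}|f|\,\d\mm .
\]

\subsection{Elliptic Estimates}

The space is proper and geodesic, and $\mm(B_s(y))\le C(s/t)^N\mm(B_t(y))$ for $t\le s$. In particular the weak $(1,1)$ maximal inequality holds locally, and every Radon measure $\mu$ satisfies
\begin{equation}\label{eq:lebesgue}
\big|\mu-\tfrac{\d\mu}{\d\mm}(x)\,\mm\big|(B_r(x))=o\big(\mm(B_r(x))\big)\qquad\text{for $\mm$-a.e.\ }x,
\end{equation}
where $\frac{\d\mu}{\d\mm}$ is the density of the absolutely continuous part. By \cite{Ra,HK} there is $\chi\in(1,\frac32]$ such that on a ball $B$ of radius $s$
\begin{equation}\label{eq:sobolev}
\Big(\fint_B|f-f_B|^\chi\Big)^{1/\chi}\le Cs\fint_B|\nabla f|,\qquad
\Big(\fint_B|v|^{2\chi}\Big)^{1/\chi}\le Cs^2\fint_B|\nabla v|^2
\end{equation}
for $f\in W^{1,2}_{\rm loc}$ and $v\in W^{1,2}_0(B)$. Summing the first inequality over dyadic radii shows that, if $w$ has Lebesgue value $0$ at $x$ and $k\ge0$, then
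\begin{equation}\label{eq:telescope}
\|\nabla w\|_r=o(r^k)\quad\Longrightarrow\quad\|w\|_r=o(r^{k+1}).
\end{equation}
We use the Sobolev-to-Lipschitz property in local form: a Lipschitz function with $|\nabla f|\le c$ a.e.\ on $B_{3r}(x)$ is $c$-Lipschitz on $B_r(x)$.

For $f\in W^{1,2}_{\rm loc}$ and a Radon measure $\mu$, we write $\bD f=\mu$ if $\int\la\nabla f,\nabla\varphi\ra\,\d\mm=-\int\varphi\,\d\mu$ for all compactly supported Lipschitz $\varphi$. If $\mu\ll\mm$, its density is $\Delta f$. Moser's iteration gives, for $c\ge0$,
\begin{equation}\label{eq:moser}
\bD f\ge-c\,\mm\ \text{ on }B_{2s}(y)\quad\Longrightarrow\quad
\operatorname*{ess\,sup}_{B_s(y)}f\le C\fint_{B_{2s}(y)}|f|+Ccs^2 .
\end{equation}
Functions with bounded Laplacian are locally Lipschitz, and harmonic ones satisfy $|\nabla h|\le C\fint_{B_{2s}(y)}|\nabla h|$ on $B_s(y)$; see \cite{Ji}. The next lemma is proved by the truncation method of Boccardo-Gallou\"et \cite{BG}.

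\begin{lemma}\label{lem:elliptic}
There is $q>1$ such that, if $\bD w$ is a measure near $\bar B_s(y)$ and $t\le s/2$, then
\[
\Big(\fint_{B_t(y)}|\nabla w|^q\Big)^{1/q}\le C\fint_{B_s(y)}|\nabla w|+C\Big(\frac st\Big)^Ns\,\frac{|\bD w|(B_s(y))}{\mm(B_s(y))}.
\]
\end{lemma}
\begin{proof}
Let $B=B_s(y)$ and let $v\in W^{1,2}_0(B)$ be such that $w-v$ is harmonic on $B$. In view of the gradient estimate for $w-v$, it suffices to bound $\|\nabla v\|_{L^q(B)}$ under the normalisation $s=\mm(B)=|\bD w|(B)=1$. The truncation $T_kv=(-k)\vee v\wedge k$ satisfies $\int|\nabla T_kv|^2=\int\la\nabla w,\nabla T_kv\ra\le k$. Hence $\mm(|v|>k)\le Ck^{-\chi}$ by \eqref{eq:sobolev}, and $\mm(|\nabla v|>\lambda)\le k\lambda^{-2}+Ck^{-\chi}$. The choice $k=\lambda^{2/(1+\chi)}$ shows that any $q<2\chi/(1+\chi)$ works.
\end{proof}

\subsection{Second Order Calculus}

We recall some facts from \cite{Sa,G18}. A \emph{test function} is a bounded Lipschitz $f\in W^{1,2}(\X)$ with $\Delta f\in W^{1,2}(\X)$. There are test cut-off functions with bounded Laplacian \cite{MN}, so that the statements below are local and apply to harmonic functions.

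A function with $\Delta f\in L^2_{\rm loc}$ has a symmetric Hessian in $L^2_{\rm loc}$. If $f,h$ are two such functions and are locally Lipschitz, then $\la\nabla f,\nabla h\ra\in W^{1,2}_{\rm loc}$ and
\begin{equation}\label{eq:product}
\d\la\nabla f,\nabla h\ra=\Hess f(\nabla h,\cdot)+\Hess h(\nabla f,\cdot).
\end{equation}
If $f,h$ are test functions, $\la\nabla f,\nabla h\ra$ has measure-valued Laplacian. The \emph{Ricci measure} is the symmetric bilinear map given by
\begin{equation}\label{eq:ricci}
{\bf Ric}(\nabla f,\nabla f):=\tfrac12\bD|\nabla f|^2-\big(\la\nabla f,\nabla\Delta f\ra+|\Hess f|^2\big)\mm\ \ge\ K|\nabla f|^2\mm .
\end{equation}

Let $n\le N$ be the essential dimension of $\X$ \cite{BS}. At a.e.\ point $x$ the only blow-up is $\R^n$, and $\mm(B_r(x))/r^n$ has a positive finite limit \cite{AHT}. The tangent module has dimension $n$ by \cite{GP}. Han \cite{Han} proved that for test functions
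\begin{equation}\label{eq:han}
\begin{aligned}
&{\bf Ric}(\nabla f,\nabla f)\ge\Big(K|\nabla f|^2+\frac{(\tr\Hess f-\Delta f)^2}{N-n}\Big)\mm&&\text{if }n<N,\\
&\tr\Hess f=\Delta f&&\text{if }n=N.
\end{aligned}
\end{equation}

\subsection{Harmonic Charts}\label{sec:charts}

A \emph{harmonic chart} is a Lipschitz map $u:\Omega\to\R^n$ with harmonic components, defined on an open set $\Omega$. We put
\[
G^{ij}:=\la\nabla u_i,\nabla u_j\ra,\qquad\Omega^+:=\{\det G>0\},\qquad(G_{ij}):=G^{-1}\ \text{ on }\Omega^+ .
\]
By \cite{BPS}, countably many sets $\Omega^+$ cover $\mm$-almost all of $\X$. On $\Omega^+$ the fields $\nabla u_i$ form a basis of the tangent module. For smooth $F$ we have $\Delta(F\circ u)=G^{ij}\partial_{ij}F(u)$, and \eqref{eq:product} gives
\begin{equation}\label{eq:koszul}
2\Hess u_i(\nabla u_j,\nabla u_k)=\la\nabla G^{ij},\nabla u_k\ra+\la\nabla G^{ik},\nabla u_j\ra-\la\nabla G^{jk},\nabla u_i\ra .
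\end{equation}

\begin{lemma}\label{lem:colip}
There is $\delta>0$, depending only on $K,N$ and ${\rm Lip}(u)$, with the following property. If $s=\sfd(y,z)\le\delta$, $B_{s/\delta}(y)\subset\Omega$ and $\fint_{B_t(y)}|G-I|\le\delta$ for all $t\in[s,s/\delta]$, then $|u(y)-u(z)|\ge s/2$.
\end{lemma}
\begin{proof}
Take counterexamples with $\delta\to0$ and rescale them so that $s=1$. A subsequence converges to an $\RCD(0,N)$ space, and the maps converge to a harmonic map with $G\equiv I$ \cite{AH}. By the functional splitting theorem \cite[Lemma 1.21]{ABS}, the limit space is $\R^n\times Z$ and the limit map is the projection. The essential dimension is lower semicontinuous \cite{Ki}, so $Z$ is a point. The limit map is thus an isometry, a contradiction.
\end{proof}

Let $f\in W^{1,2}_{\rm loc}(\Omega)$ and write $\d f=a_i\,\d u_i$ on $\Omega^+$. Consider the Lebesgue points of $|\d f-c_i\,\d u_i|$ for $c\in\mathbb Q^n$, and use \eqref{eq:telescope}. We find, for a.e.\ $x\in\Omega^+$, an affine function $P$ with gradient $a(x)$ such that
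\begin{equation}\label{eq:first}
\|f-P\circ u\|_r+r\|\nabla(f-P\circ u)\|_r=o(r).
\end{equation}

By a \emph{generic point} we mean a point $x\in\Omega^+$ at which all the a.e.\ statements in use hold, and which is a Lebesgue point of the countably many locally integrable functions in use. At such a point we \emph{normalise} the chart by an affine map of $\R^n$, so that $u(x)=0$ and $G(x)=I$. This only replaces the functions in use by linear combinations of them. Then $\|G-I\|_r=O(r)$ by \eqref{eq:first}, and Lemma \ref{lem:colip} provides a ball $U$ centred at $x$ such that
\begin{equation}\label{eq:proper}
|u(z)|\ge\tfrac12\sfd(x,z)\qquad\text{for all }z\in U .
\end{equation}
We always restrict $u$ to $U$, which we shrink when needed. Thus, if $\varphi\in C_c(\BB_r)$, the function $\varphi\circ u$ has compact support in $B_{2r}(x)$.

\section{Functions with Measure-Valued Laplacian}\label{sec:functions}

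\begin{definition}[Twice differentiable function]
Let $u:\Omega\to\R^n$ be a harmonic chart. A function $f\in W^{1,2}_{\rm loc}(\Omega)$ is \emph{twice differentiable} at $x$ if there is a polynomial $P$ of degree at most two with
\[
\|f-P\circ u\|_r+r\|\nabla(f-P\circ u)\|_r=o(r^2).
\]
\end{definition}

We start with functions that have a Hessian.

\begin{lemma}\label{lem:regular}
Let $f$ be locally Lipschitz with $\Delta f\in L^2_{\rm loc}(\Omega)$. Then $f$ is twice differentiable at a.e.\ $x\in\Omega^+$. More precisely, normalise $u$ at $x$ and let $\tilde f$ be $f$ minus its first order expansion \eqref{eq:first}. Then the polynomial of $\tilde f$ is $\frac12b_{ij}p_ip_j$, where $b_{ij}=\Hess\tilde f(\nabla u_i,\nabla u_j)(x)$.
\end{lemma}
\begin{proof}
The functions $F_i=\la\nabla\tilde f,\nabla u_i\ra$ are linear combinations of the Sobolev functions $\la\nabla f,\nabla u_i\ra$ and $G^{ij}$, so they satisfy \eqref{eq:first} at a generic $x$. Since $\nabla\tilde f$ vanishes at $x$, \eqref{eq:product} gives $\|F_i-b_{ij}u_j\|_r=o(r)$. Put $w=\tilde f-\frac12b_{ij}u_iu_j$. As $b$ is symmetric,
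\[
\la\nabla w,\nabla u_i\ra=F_i-G^{ik}b_{kj}u_j,
\]
and the $\|\cdot\|_r$-norm of this function is $o(r)$. This controls $|\nabla w|$ on $\{|G-I|\le\frac12\}$. The complement of that set has relative measure $o(r)$ in $B_r(x)$, by \eqref{eq:first} for $G$ and Chebyshev's inequality, and $|\nabla w|$ is bounded. Hence $\|\nabla w\|_r=o(r)$, and \eqref{eq:telescope} concludes the proof.
\end{proof}

\begin{theorem}\label{thm:functions}
Let $f\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}(\Omega)$ have measure-valued Laplacian. Then $f$ is twice differentiable at a.e.\ $x\in\Omega^+$, with a polynomial $P$ depending measurably on $x$. In the chart normalised at $x$,
\begin{equation}\label{eq:coeff}
f(x)=P(0),\qquad\la\nabla f,\nabla u_i\ra(x)=\partial_iP(0),\qquad\frac{\d\bD f}{\d\mm}(x)=\partial_{ii}P .
\end{equation}
\end{theorem}
\begin{proof}
After multiplication by a test cut-off we may assume that $f\in W^{1,2}\cap L^\infty(\X)$ has compact support. With $M=|\bD f|(\X)$, approximation gives $|\int\la\nabla f,\nabla\varphi\ra|\le M\|\varphi\|_\infty$ for all $\varphi\in W^{1,2}\cap L^\infty$. Given $\lambda>0$, let $w\in W^{1,2}\cap L^1$ minimise
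\[
\frac12\int|\nabla(f-w)|^2\,\d\mm+\lambda\int|w|\,\d\mm .
\]
A minimiser exists: truncating $f-w$ at $\pm\|f\|_\infty$ increases neither term, so there is a minimising sequence bounded in $L^1\cap L^\infty$, and hence in $W^{1,2}$.

Put $h=f-w$. Minimality gives $|\int\la\nabla h,\nabla\varphi\ra|\le\lambda\int|\varphi|$, that is $|\Delta h|\le\lambda$. So Lemma \ref{lem:regular} applies to $h$. Next compare $w$ with $w-tT_\eps w$, whose absolute value is $|w|-t|T_\eps w|$, and let $t\downarrow0$. We get
\[
\lambda\int|T_\eps w|\le\int\la\nabla h,\nabla T_\eps w\ra\le\int\la\nabla f,\nabla T_\eps w\ra\le M\eps .
\]
Dividing by $\eps$ and letting $\eps\downarrow0$ we find $\mm(w\ne0)\le M/\lambda$.

Since $\lambda$ is arbitrary, it now suffices to show that $w$ is twice differentiable, with zero polynomial, at a.e.\ $x\in\{w=0\}$. We may assume that $\{w=0\}$ has density one at $x$ and that $|\bD w|(B_r(x))\le C\mm(B_r(x))$. As $\nabla w=0$ a.e.\ on $\{w=0\}$, H\"older's inequality and Lemma \ref{lem:elliptic} give
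\[
\|\nabla w\|_r\le o(1)\Big(\fint_{B_r(x)}|\nabla w|^q\Big)^{1/q}\le o(1)\big(\|\nabla w\|_{2r}+r\big).
\]
By iteration $\|\nabla w\|_r/r$ is bounded, and then the same inequality shows that it tends to zero. Now apply \eqref{eq:telescope}. Measurability of $P$ follows from the formula in Lemma \ref{lem:regular}.

The first two identities in \eqref{eq:coeff} hold at Lebesgue points. For the third, test with $\varphi_r=(1-\sfd(x,\cdot)/r)^+$:
\[
\int\varphi_r\,\d\bD f-\int\varphi_rG^{ij}\partial_{ij}P\,\d\mm=-\int\la\nabla\varphi_r,\nabla(f-P\circ u)\ra\,\d\mm=o\big(\mm(B_r(x))\big).
\]
The identity follows from \eqref{eq:lebesgue}.
\end{proof}

\section{Osculating Manifolds}\label{sec:osc}

\subsection{Definition and Uniqueness of the Curvature}

\begin{definition}[Osculating manifold]\label{def:osc}
Let $g$ be a smooth complete Riemannian metric on $\R^n$ and $\nn=e^{-V}{\rm vol}_g$ with $V$ smooth. Let $U$ be a ball centred at $x\in\X$, and let $u:U\to\R^n$ be Lipschitz with $u(x)=0$ and $|u|\ge c\,\sfd(x,\cdot)$ for some $c>0$. Put
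\[
{\sf e}(y,z):=\sfd(y,z)-\sfd_g(u(y),u(z)).
\]
We say that $(g,\nn,u)$ \emph{osculates} $\X$ at $x$ if, as $r\downarrow0$,
\begin{itemize}
\item[\rm(i)] $|u_*(\mm|_U)-\nn|(\BB_r)=o(r^{n+2})$,
\item[\rm(ii)] ${\sf e}(y,z)\ge-o(r^2)\,\sfd(y,z)$, uniformly in $y,z\in B_r(x)$,
\item[\rm(iii)] $\displaystyle\fint_{B_r(x)}|{\sf e}(x,z)|\,\d\mm(z)+\fint_{B_r(x)}\fint_{B_r(x)}|{\sf e}(y,z)|\,\d\mm(y)\,\d\mm(z)=o(r^3)$.
\end{itemize}
The Riemann tensor of $g$ at $0$ is then called the \emph{curvature of $\X$ at $x$} and is denoted by $R_x$.
\end{definition}

The terminology is justified by the following result.

\begin{proposition}\label{prop:unique}
Let $(g,\nn,u)$ and $(g',\nn',u')$ osculate $\X$ at $x$, and let $R,R'$ be their Riemann tensors at $0$. Then $R=A^*R'$ for some linear isometry $A:(\R^n,g_0)\to(\R^n,g'_0)$. If $u'=A_0u+o(\sfd(x,\cdot))$ with $A_0$ linear, one can take $A=A_0$.
\end{proposition}
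\begin{proof}
Pass to normal coordinates for both metrics. Fix points $a_1,\dots,a_k\in\R^n$ on which no nonzero polynomial of degree at most two vanishes identically. By (i), for each $\eps>0$ the set $\{|u-ra_i|<\eps r\}$ has measure at least $c_\eps r^n$, and it lies in $B_{Cr}(x)$. By (iii), Chebyshev's inequality and a diagonal argument, we find points $y_i^r\in B_{Cr}(x)$ such that $a_i^r:=u(y_i^r)/r\to a_i$ and both errors ${\sf e},{\sf e}'$ are $o(r^3)$ on all pairs from $\{x,y_1^r,\dots,y_k^r\}$.

Put $b_i^r:=u'(y_i^r)/r$. Then $|a_i^r|=|b_i^r|+o(r^2)$ and, by \eqref{eq:riemann},
\begin{equation}\label{eq:compare}
|a_i^r-a_j^r|^2-\tfrac{r^2}3R(a_i^r,a_j^r,a_j^r,a_i^r)=|b_i^r-b_j^r|^2-\tfrac{r^2}3R'(b_i^r,b_j^r,b_j^r,b_i^r)+o(r^2).
\end{equation}
So the Gram matrices of $(a_i^r)$ and $(b_i^r)$ differ by $O(r^2)$. Along a sequence of radii, $b_i^r\to Aa_i$ for a linear isometry $A$, which equals $A_0$ under the last assumption.

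Given $v,w\in\R^n$, the choice of the $a_i$ provides numbers $\lambda_i$ with
\[
\textstyle\sum_i\lambda_i=0,\qquad\sum_i\lambda_ia_i=0,\qquad\sum_i\lambda_i\,a_i\otimes a_i=v\otimes v+w\otimes w .
\]
Since the $a_i$ affinely span $\R^n$, there are $\lambda_i^r\to\lambda_i$ with $\sum_i\lambda_i^r=0$ and $\sum_i\lambda_i^ra_i^r=0$. The comparison of the Gram matrices gives $\sum_i\lambda_i^rb_i^r=O(r^2)$. Multiply \eqref{eq:compare} by $\lambda_i^r\lambda_j^r$ and sum. The squared distances contribute $0$ on the left and $-2|\sum_i\lambda_i^rb_i^r|^2=O(r^4)$ on the right. Dividing by $r^2$ and passing to the limit we obtain $R(v,w,w,v)=(A^*R')(v,w,w,v)$, and sectional curvatures determine the tensor.
\end{proof}

\subsection{Existence}

\begin{theorem}[Existence of the curvature]\label{thm:main}
An $\RCD(K,N)$ space with $N<\infty$ has an osculating manifold at $\mm$-a.e.\ point. Given a harmonic chart $u$, at a.e.\ $x\in\Omega^+$ the map can be taken to be $u$ itself, normalised at $x$.
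\end{theorem}
\begin{proof}
Fix a generic $x\in\Omega^+$, normalise $u$, and let $g^{ij}$ be the polynomial of $G^{ij}$ given by Theorem \ref{thm:functions}. As $g^{ij}(0)=\delta_{ij}$, near $0$ the inverse matrix $(g_{ij})$ is a Riemannian metric $g$. We extend it to $\R^n$, keeping it uniformly close to the Euclidean one. Then
\begin{equation}\label{eq:H}
H:=G-g^{-1}\circ u\qquad\text{satisfies}\qquad\|H\|_r+r\|\nabla H\|_r=o(r^2).
\end{equation}
Constants may now depend on $x$. Fix a smooth function $\eta$ on symmetric matrices with $0\le\eta\le1$, equal to $1$ on $\{|G-I|\le\frac14\}$ and supported in $\{|G-I|<\frac12\}$. For $U$ small we have $1-\eta(G)\le C|H|$.

\medskip\noindent\textsc{Step 1: the measure.}
The fields $Z_k=\eta(G)G_{kj}\nabla u_j$ satisfy $\la Z_k,\nabla u_i\ra=\eta(G)\delta_{ik}$ and $\Div Z_k=\la\nabla(\eta(G)G_{kj}),\nabla u_j\ra$. Expand this by the chain rule, and replace $\nabla G$ by $\nabla(g^{-1}\circ u)$ and $G$ by $g^{-1}\circ u$. This gives
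\[
|\Div Z_k-\eta(G)\beta_k(u)|\le C(|H|+|\nabla H|),\qquad\beta_k:=g^{lj}\partial_lg_{kj}.
\]
Let $\nu=u_*(\eta(G)\mm|_U)$. For $\varphi\in C_c^\infty(\BB_r)$ we have $\int\partial_k\varphi\,\d\nu=-\int\varphi(u)\Div Z_k\,\d\mm$. Hence, near $0$, $\nu$ is a $BV$ function and $|D\nu-\beta\nu|(\BB_r)=o(r^{n+1})$. Also, $\nu(\BB_r)$ is comparable to $r^n$.

Write $\beta(p)=-\nabla Q(p)+Sp+O(|p|^2)$, where $Q$ is a polynomial of degree at most two and $S$ is an antisymmetric matrix. The function $\vartheta=e^Q\nu$ satisfies
\begin{equation}\label{eq:theta}
|D\vartheta-\vartheta\,Sp|(\BB_r)=o(r^{n+1}).
\end{equation}
In particular $|D\vartheta|(\BB_r)=O(r^{n+1})$, so the Euclidean Poincar\'e inequality gives $\fint_{\BB_r}|\vartheta-c|=O(r^2)$ for some $c>0$. Test \eqref{eq:theta} with the divergence-free field $\phi(|p|/r)Sp$, where $\phi\ge0$ is a cut-off. We get $\int\phi(|p|/r)|Sp|^2\vartheta\,\d p=o(r^{n+2})$, whence $S=0$. Now \eqref{eq:theta} gives $\fint_{\BB_r}|\vartheta-c|=o(r^2)$. Since $\|1-\eta(G)\|_r=o(r^2)$, property (i) holds with $\nn:=ce^{-Q}\mathcal L^n$.

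For later use, note that $g^{ik}\beta_k=-\partial_lg^{il}$. So the weighted Laplacian of $(g,\nn)$ satisfies
\begin{equation}\label{eq:modelharm}
\Delta_\nn p_i=\partial_lg^{il}-g^{ik}\partial_kQ=O(|p|^2).
\end{equation}

\medskip\noindent\textsc{Step 2: lower bound for the distance.}
By \eqref{eq:ricci}, $\bD H(e,e)\ge-C\mm$ on $U$ for every unit vector $e$. Apply \eqref{eq:moser} on balls of radius $\tau r$ centred in $B_{3r}(x)$. We get $H\le(C\tau^{-N}o(r^2)+C\tau^2r^2)I$ a.e.\ on $B_{3r}(x)$. Since $\tau\in(0,1)$ is arbitrary, $H\le o(r^2)I$ there. For $y\in B_r(x)$ put
\[
\rho_y:=\sfd_g(u(y),u(\cdot)).
\]
By the chain rule
\begin{equation}\label{eq:gradrho}
|\nabla\rho_y|\le1+o(r^2)\qquad\text{a.e.\ on }B_{3r}(x),
\end{equation}
uniformly in $y$. The Sobolev-to-Lipschitz property gives (ii).

\medskip\noindent\textsc{Step 3: upper bound for the distance from a good point.}
Call $y\in B_r(x)$ \emph{good} if $\mm(B_t(y))=O(t^n)$ as $t\downarrow0$ and $\sfd(y,z)\le2|u(y)-u(z)|$ for all $z\in B_{12r}(x)$. We claim that for such $y$
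\begin{equation}\label{eq:hardy}
\fint_{B_r(x)}{\sf e}(y,z)^+\,\d\mm(z)\le C\int_{B_{12r}(x)}\frac{|H|(z)}{|u(y)-u(z)|^{n-1}}\,\d\mm(z).
\end{equation}
Write $\rho=\rho_y$ and $f=(\sfd(y,\cdot)-\rho)^+$. By Step 2 and \eqref{eq:proper} we have $B_r(x)\subset\{\rho<4r\}\subset B_{12r}(x)$. On this set $f\le\sfd(y,\cdot)\le4\rho$ and, away from $y$,
\[
\big||\nabla\rho|^2-1\big|\le C|H|,\qquad\Delta\rho\le\frac{n-1}\rho+\Lambda+\frac{C|H|}\rho,
\]
where $\Lambda$ depends only on $g$. Consequently $\la\nabla f,\nabla\rho\ra\le(|\nabla\rho|-|\nabla\rho|^2)^+\le C|H|$. For $\eps\ll r$ consider
\[
Y:=\rho^{1-n}e^{-\Lambda\rho}\Big(1-\frac\rho{4r}\Big)^+\Big(\frac\rho\eps\wedge1\Big)^n\nabla\rho .
\]
This is $\nabla(\rho^2)$ times a compactly supported Lipschitz function. We have $|\Div Y|\le C\eps^{-n}$ on $\{\rho\le\eps\}$, and
\[
\Div Y\le-cr^{-n}+C\rho^{-n}|H|\qquad\text{on }\{\eps<\rho<4r\}.
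\]
The identity $\int f\Div Y+\la\nabla f,Y\ra\,\d\mm=0$ therefore gives
\[
cr^{-n}\int_{\{\eps<\rho<4r\}}f\le C\int_{\{\rho<4r\}}\rho^{1-n}|H|+C\eps^{1-n}\mm(B_{5\eps}(y)).
\]
Letting $\eps\downarrow0$ proves \eqref{eq:hardy}.

\medskip\noindent\textsc{Step 4: conclusion.}
By Step 2, only ${\sf e}^+$ has to be estimated in (iii). The point $x$ is good. For $y=x$, a sum over dyadic annuli and \eqref{eq:H} show that the right hand side of \eqref{eq:hardy} is $o(r^3)$. This settles the first term.

For the second, we remove two sets from $B_r(x)$. The first consists of the points $y$ with $\fint_{B_t(y)}|H|>\delta/2$ for some $t\le13r/\delta$. By \eqref{eq:H} and the maximal inequality it has measure $o(r^{n+2})$. Almost all other points are good by Lemma \ref{lem:colip}, because $|G-I|\le|H|+Cr$ on the balls involved. The second set is $u^{-1}(E)$, where $E\subset\BB_{2r}$ is the positive set in a Hahn decomposition of $u_*\mm-2\nn$. By (i), $u_*\mm(E)\le2(u_*\mm-\nn)(E)=o(r^{n+2})$.

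The remaining set $\mathcal G$ satisfies $u_*(\mm|_{\mathcal G})\le C\mathcal L^n|_{\BB_{2r}}$. Thus $\int_{\mathcal G}|u(y)-p|^{1-n}\,\d\mm(y)\le Cr$ for every $p$. Integrate \eqref{eq:hardy} over $\mathcal G$, and use ${\sf e}\le2r$ for $y\notin\mathcal G$:
\[
\fint_{B_r(x)}\fint_{B_r(x)}{\sf e}^+\le Cr\|H\|_{12r}+2r\,o(r^2)=o(r^3).\qedhere
\]
\end{proof}

For the rest of the paper $x$ is a generic point, and $u,g,\nn,V,H,\eta$ are the objects of this proof.

\subsection{Volume of Small Balls}

\begin{theorem}\label{thm:volume}
For $\mm$-a.e.\ $x\in\X$ we have $\mm(B_r(x))=\nn(B_r^g(0))+o(r^{n+2})$. Equivalently,
\[
\mm(B_r(x))=e^{-V(0)}\omega_nr^n\Big(1-\frac{({\rm Scal}_g+3\Delta_gV-3|\nabla V|^2)(0)}{6(n+2)}\,r^2+o(r^2)\Big).
\]
\end{theorem}
\begin{proof}
The equivalence is the classical expansion for $(g,\nn)$. Put $v(r)=\mm(B_r(x))$, $\bar v(r)=\nn(B_r^g(0))$ and $\rho=\rho_x$. Since $\int_0^rv=\int(r-\sfd(x,\cdot))^+\,\d\mm$, and similarly for $\bar v$, properties (i) and (iii) give
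\begin{equation}\label{eq:intvol}
\int_0^r(v-\bar v)\,\d t=o(r^{n+3}).
\end{equation}
To remove the integral we prove a reverse Bishop-Gromov inequality. The symmetric difference of $B_r(x)$ and $\{\rho<r\}$ lies in
\[
\big(B_{3r}(x)\cap\{|{\sf e}(x,\cdot)|>r^2\}\big)\cup\{|\rho-r|\le r^2\},
\]
which has measure $O(r^{n+1})$ by (i) and (iii). Using (i) again we deduce $\int_{B_r(x)}u\,\d\mm=O(r^{n+2})$. Now $\Delta(\rho^2/2)=n+b\cdot u+O(|u|^2+|H|)$ for some $b\in\R^n$. Integrate this against cut-off functions of $\sfd(x,\cdot)$ approximating the indicator of $B_r(x)$. By (ii) and \eqref{eq:gradrho}, for a.e.\ $r$,
\[
nv(r)-Cr^{n+2}\le\int_{B_r(x)}\Delta(\rho^2/2)\,\d\mm\le(1+Cr^2)\,rv'(r).
\]
As $v$ is nondecreasing, $D(r):=(v-\bar v)(r)/r^n$ satisfies $D'\ge-Cr$ in the sense of distributions. Applying \eqref{eq:intvol} on $[(1-\tau)r,r]$ and on $[r,(1+\tau)r]$, we find $|D(r)|\le C\tau r^2+o(r^2)$ for every $\tau\in(0,\frac12)$.
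\end{proof}

\section{Equivalence of Geometric and Analytic Curvature}\label{sec:equiv}

We identify $(\R^n,g_0)$ with the fibre at $x$ of the tangent bundle of \cite{GP}, by sending the canonical basis $(e_i)$ to $(\nabla u_i(x))$. If $u'$ is another chart normalised at $x$, then \eqref{eq:first}, Lipschitz continuity and doubling give $u'=A_0u+o(\sfd(x,\cdot))$, where $A_0$ is the change of basis. By Proposition \ref{prop:unique}, $x\mapsto R_x$ is thus a measurable tensor field that does not depend on the chart.

Gigli's Riemann tensor \cite{G19} is the functional ${\bf R}(X,Y,Z,W)$ on test functions $\varphi$ obtained from the formal expression
\[
\int\varphi\,\la\nabla_X\nabla_YZ-\nabla_Y\nabla_XZ-\nabla_{[X,Y]}Z,W\ra\,\d\mm
\]
by integrating the outer derivatives by parts. For instance, the first term stands for
\[
-\int\la\nabla_YZ,\nabla_X(\varphi W)\ra+\varphi\la\nabla_YZ,W\ra\Div X\,\d\mm .
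\]

\begin{theorem}[Equivalence of the two curvatures]\label{thm:equiv}
Let $u$ be a harmonic chart and $f$ a test function. For a.e.\ $x\in\Omega^+$ the following hold, with $u$ normalised at $x$ and the tensors of the osculating manifold evaluated at $0$.
\begin{itemize}
\item[\rm(a)] If $\phi\in C_c^\infty(\R^n)$ has nonzero integral and $\varphi_r=\phi(u/r)$, then
\[
\lim_{r\downarrow0}\frac{{\bf R}(\nabla u_i,\nabla u_j,\nabla u_k,\nabla u_l)(\varphi_r)}{\int\varphi_r\,\d\mm}=R_x(e_i,e_j,e_k,e_l).
\]
\item[\rm(b)] $\displaystyle\frac{\d\,{\bf Ric}(\nabla f,\nabla f)}{\d\mm}(x)=({\rm Ric}_g+\Hess_gV)(\nabla f(x),\nabla f(x))$.
\item[\rm(c)] ${\rm Ric}_g+\Hess_gV\ge Kg$. If $n<N$, then ${\rm Ric}_g+\Hess_gV-\frac{\d V\otimes\d V}{N-n}\ge Kg$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $h_{ijk}=\Hess u_i(\nabla u_j,\nabla u_k)$, and let $\bar h_{ijk}$ be the same expression for the coordinates $p_i$ on $(\R^n,g)$. Formula \eqref{eq:koszul} holds in both spaces, so \eqref{eq:coeff} and \eqref{eq:H} give
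\begin{equation}\label{eq:christoffel}
h_{ijk}(x)=\bar h_{ijk}(0),\qquad\|h_{ijk}-\bar h_{ijk}\circ u\|_r=o(r).
\end{equation}

(a) The fields $\nabla u_i$ are divergence-free, so the numerator equals
\[
\int h_{kil}\la\nabla\varphi_r,\nabla u_j\ra-h_{kjl}\la\nabla\varphi_r,\nabla u_i\ra+\varphi_r\,\mathcal Q\ \d\mm ,
\]
where $\mathcal Q\in L^1_{\rm loc}$ is quadratic in $\Hess u$. By \eqref{eq:modelharm} the same formula holds on $(\R^n,g,\nn)$ up to $O(r^{n+2})$. By \eqref{eq:christoffel}, the Lebesgue value of $\mathcal Q$ at $x$ is the value of its smooth counterpart at $0$. Since $\la\nabla\varphi_r,\nabla u_j\ra=r^{-1}G^{aj}\partial_a\phi(u/r)$, it follows from \eqref{eq:H}, \eqref{eq:christoffel} and Definition \ref{def:osc}(i) that the two integrals differ by $o(r^n)$. On the smooth manifold the claim is clear.

(b) First let $f$ be a linear combination of the $u_i$. By \eqref{eq:coeff} and \eqref{eq:modelharm}, the density of $\bD G^{ij}$ at $x$ is $\Delta_\nn g^{ij}(0)$. The Hessians agree by \eqref{eq:christoffel}, and $\nabla\Delta_\nn p_i(0)=0$. So (b) follows by comparing \eqref{eq:ricci} with the Bochner formula on $(\R^n,g,\nn)$.

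For general $f$, let $\tilde f$ and $b$ be as in Lemma \ref{lem:regular}. The density at $x$ of ${\bf Ric}-K\la\cdot,\cdot\ra\mm$ is a nonnegative quadratic form on the span of $\nabla f,\nabla u_1,\dots,\nabla u_n$. By the Cauchy-Schwarz inequality it suffices to show that this form vanishes on $\nabla\tilde f$.

The function $|\nabla\tilde f|^2$ is a linear combination of $|\nabla f|^2$, $\la\nabla f,\nabla u_i\ra$ and $G^{ij}$, so it has a polynomial $P$ at $x$ as in Theorem \ref{thm:functions}. On the other hand, Lemma \ref{lem:regular} gives $\||\nabla\tilde f|-|bu|\|_r=o(r)$. Thus $r^{-2}(P(u)-|bu|^2)$ tends to zero in the normalised measure of $B_r(x)$, and Definition \ref{def:osc}(i) forces $P(p)=|bp|^2$. By \eqref{eq:coeff}, the density of $\frac12\bD|\nabla\tilde f|^2$ at $x$ is $b_{ij}b_{ij}=|\Hess\tilde f|^2(x)$. As $\nabla\tilde f(x)=0$, this proves the claim.

(c) By \eqref{eq:christoffel} and \eqref{eq:modelharm}, $\tr\Hess u_i(x)=\Delta_gp_i(0)=\partial_iV(0)$. Now combine (b) with \eqref{eq:ricci} and \eqref{eq:han}.
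\end{proof}

\section{Gromov-Hausdorff Expansion on Non-Collapsed Spaces}\label{sec:nc}

In this section $\X$ is non-collapsed in the sense of \cite{DPG}, that is $N=n$ and $\mm=\mathcal H^n$. Then $\mm(B_t(y))$ is comparable to $t^n$, locally uniformly, and $\mm(B_r(x))/(\omega_nr^n)\to1$ at a.e.\ $x$.

\begin{theorem}[Uniform expansion]\label{thm:uniform}
Let $(\X,\sfd,\mathcal H^n)$ be an $\RCD(K,n)$ space. For a.e.\ $x\in\X$, the triple $(g,{\rm vol}_g,u)$ osculates $\X$ at $x$ and
\[
\sup_{y,z\in B_r(x)}\big|\sfd(y,z)-\sfd_g(u(y),u(z))\big|=o(r^3),\qquad\sfd_{\rm GH}\big(B_r(x),B_r^g(0)\big)=o(r^3).
\]
\end{theorem}

The proof occupies the next two subsections.

\subsection{A Monotonicity Formula}

By \eqref{eq:ricci}, for a large constant $C$ the matrix-valued measure $\mu:=\bD G+CI\mm$ is nonnegative on $U$, and its trace $\sigma$ satisfies $\sigma\ge(1+|\Hess u|^2)\mm$. Hence
\begin{equation}\label{eq:mu}
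|\bD H-\mu|\le C\mm,\qquad|\bD H|+|\nabla H|^2\mm\le C\sigma .
\end{equation}
For $a\in\R^n$ put $E_t(a)=\{z\in U:|u(z)-a|<t\}$. Let $\mu_a$ be the radial component of $\mu$ with respect to $a$, namely
\[
\mu_a:=\omega_i\omega_j\mu^{ij}\ge0,\qquad\omega=\frac{u-a}{|u-a|}\quad\text{on }\{u\ne a\}.
\]
Fix a smooth nonincreasing $\phi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Put $\gamma=(\chi-1)/2\in(0,\frac14]$.

\begin{proposition}\label{prop:mono}
There are $C,\tau_0>0$ such that the following holds for all $\tau\le\tau_0$ and $M\ge2$, provided $r$ is small enough in terms of $\tau$ and $M$. If $y\in B_{10r}(x)$, $|a-u(y)|\le r^M$ and $t\in[r^M,r]$, then
\begin{equation}\label{eq:morrey}
\sigma(B_t(y))\le Cr^2t^{n-2},\qquad\fint_{B_t(y)}\big(r|H|+|H|^2\big)\le r^{2+2\gamma},\qquad E_t(a)\subset B_{4t}(y).
\end{equation}
Moreover
\begin{equation}\label{eq:radial}
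\int_{\{r^M\le|u-a|\le\tau r/2\}}|u-a|^{2-n}\,\d\mu_a\le C\tau r^2 .
\end{equation}
\end{proposition}
\begin{proof}
Constants do not depend on $\tau,M,r$. Let $L\ge1$ be a Lipschitz constant for $u$. By \eqref{eq:lebesgue} at $x$, for small $r$ we have
\begin{equation}\label{eq:start}
\sigma(B_t(y))\le Ct^n\qquad\text{for }t\in[\tau r/2L,r].
\end{equation}
We argue by induction on the scale. Suppose that, for some $s\in[r^M,\tau r]$,
\begin{equation}\label{eq:induction}
\sigma(B_t(y))\le r^2t^{n-2}\qquad\text{for }t\in[s,\tau r].
\end{equation}
For small $\tau_0$ this holds with $s=\tau r/2L$, by \eqref{eq:start}.

\medskip\noindent\textsc{Step 1: \eqref{eq:morrey} holds for $t\in[s,r]$.}
The first bound is clear. Put $\alpha(t)=t\fint_{B_t(y)}|\nabla H|$. By Lemma \ref{lem:elliptic} and \eqref{eq:mu}, $\alpha(\kappa t)\le C\kappa\,\alpha(t)+C_\kappa r^2$ for $\kappa\le\frac12$ and $t\in[s,r]$. Fix $\kappa$ with $C\kappa\le\frac12$. By \eqref{eq:H} we have $\alpha\le r^2$ on $[\kappa r,r]$, so iteration gives $\alpha\le Cr^2$ on $[s,r]$.

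Summing \eqref{eq:sobolev} over dyadic radii, we get $(\fint_{B_t(y)}|H|^\chi)^{1/\chi}\le CMr^2\log(1/r)$. Since $H$ is bounded and $2\chi=2+4\gamma$, the second bound follows.

In particular $\fint_{B_t(y)}|G-I|\le Cr$ for $t\in[s,r]$. For $t\ge r$ this average is at most $Ct$, by the expansion at $x$. By \eqref{eq:proper} we have $E_r(a)\subset B_{Cr}(y)$. So Lemma \ref{lem:colip} gives $|u(z)-u(y)|\ge\sfd(y,z)/2$ for all $z\in E_r(a)$ with $\sfd(y,z)\ge s$. On $E_t(a)$ we have $|u-u(y)|<2t$, and the inclusion follows.

We note for later use that, since $|G-I|\le Cr+|H|$,
\begin{equation}\label{eq:quadratic}
\int_{E_t(a)}|H|\,|G-I|\,\d\mm\le Cr^{2+2\gamma}t^n\qquad\text{for }t\in[s,\tau r].
\end{equation}

\medskip\noindent\textsc{Step 2: the Bianchi identity.}
For a matrix-valued function $F$ put
\[
\mathcal B_j(F):=\la\nabla F^{ij},\nabla u_i\ra-\tfrac12\la\nabla F^{ii},\nabla u_j\ra .
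\]
By \eqref{eq:product}, $\mathcal B_j(G)=\Hess u_j(\nabla u_i,\nabla u_i)$. By \eqref{eq:han}, $G_{ik}\Hess u_j(\nabla u_i,\nabla u_k)=0$ on $\Omega^+$. With \eqref{eq:koszul} this gives $|\mathcal B_j(G)|\le C|G-I||\nabla G|$ where $|G-I|\le\frac12$, and elsewhere the same bound is trivial. Also $\mathcal B_j(g^{-1}\circ u)(x)=\mathcal B_j(G)(x)=0$ by \eqref{eq:coeff}, so $|\mathcal B_j(g^{-1}\circ u)|\le C(r+|H|)$ on $B_{11r}(x)$. Altogether
\[
|\mathcal B_j(H)|\le C(r+|H|)(1+|\nabla H|).
\]
By \eqref{eq:mu}, $\fint_{B_t(y)}|\nabla H|^2\le Cr^2/t^2$. Together with Step 1 and the Cauchy-Schwarz inequality, this yields
\begin{equation}\label{eq:bianchi}
\fint_{B_t(y)}|\mathcal B_j(H)|\le C\big(r+r^{2+\gamma}/t\big)\qquad\text{for }t\in[s,r].
\end{equation}

\medskip\noindent\textsc{Step 3: monotonicity.}
For $t\in[s,\tau r]$ define on $\R^n$
\[
\xi(p)=\phi(|p-a|/t)(p-a),\qquad S_{ij}=\partial_i\xi_j-\tfrac12\delta_{ij}\Div\xi,\qquad\zeta=\Delta\xi .
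\]
Then $|D^k\xi|\le Ct^{1-k}$ for $k\le3$. Integrate by parts on $\X$, using \eqref{eq:quadratic} to replace $G$ by $I$ and conversely. Up to errors $O(t^n+r^{2+2\gamma}t^{n-2})$ we obtain
\[
\int S_{ij}(u)\,\d\mu^{ij}\simeq\int H^{ij}(\Delta S_{ij})(u)\,\d\mm
=\int\big(H^{ij}-\tfrac12H^{kk}\delta_{ij}\big)\partial_i\zeta_j(u)\,\d\mm
\simeq-\int\zeta_j(u)\,\mathcal B_j(H)\,\d\mm .
\]
By \eqref{eq:bianchi} on $B_{4t}(y)$ we conclude that $t^{2-n}\int S_{ij}(u)\,\d\mu^{ij}=O(rt+r^{2+\gamma})$.

Now write $\varrho=|u-a|/t$ and $\Theta(t)=t^{2-n}\int\phi(\varrho)\,\d\sigma$. We have
\[
S_{ij}(u)=\tfrac12\big((2-n)\phi(\varrho)-\varrho\phi'(\varrho)\big)\delta_{ij}+\varrho\phi'(\varrho)\,\omega_i\omega_j ,
\]
so the last estimate reads
\[
t\,\Theta'(t)=2t^{2-n}\int\varrho|\phi'(\varrho)|\,\d\mu_a+O(rt+r^{2+\gamma}).
\]
By \eqref{eq:start}, $\Theta(\tau r)\le C\tau^2r^2$. For small $r$ we also have $Mr^{2+\gamma}\log(1/r)\le\tau r^2$. Integration in $\d t/t$ therefore gives
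\begin{equation}\label{eq:monotone}
\sup_{[s,\tau r]}\Theta+\int_s^{\tau r}t^{2-n}\int\varrho|\phi'(\varrho)|\,\d\mu_a\,\frac{\d t}t\le C\tau r^2 .
\end{equation}

Take $a=u(y)$. Then $\phi(\varrho)=1$ on $B_{t/2L}(y)$, so $\sigma(B_{t/2L}(y))\le C\tau r^2t^{n-2}$ for $t\in[s,\tau r]$. If $\tau_0$ is small, this and \eqref{eq:start} give \eqref{eq:induction} with $s/2L$ in place of $s$. Hence \eqref{eq:induction} holds for $s=r^M$, and so do \eqref{eq:morrey} and \eqref{eq:monotone}. Finally \eqref{eq:radial} follows from \eqref{eq:monotone} by Fubini's theorem.
\end{proof}

\subsection{Integration Along Geodesics}

Put $s:=r^4$, $\phi_t(p):=t^{-n}\phi(|p|/t)$ and
\[
w:=\eta(G)\sqrt{\det G},\qquad W_k:=w\,G_{kj}\nabla u_j,\qquad f^\flat(a):=\int f\,\phi_s(u-a)\,w\,\d\mm .
\]
Thus $f^\flat$ is the function $f$ read in the chart and mollified at scale $s$.

\begin{lemma}\label{lem:piola}
For every $M$ we have $\int_{B_{10r}(x)}|\Div W_k|\,\d\mm=O(r^M)$. Consequently, for Lipschitz $f$ with $|f|\le1$ on $B_{10r}(x)$,
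\begin{equation}\label{eq:flat}
\partial_kf^\flat(a)=\int\phi_s(u-a)\la\nabla f,W_k\ra\,\d\mm+O(r^M)\qquad\text{for }a\in\BB_{4r}.
\end{equation}
Moreover $1^\flat=c_r+O(r^M)$ on $\BB_{4r}$, for a number $c_r\in[C^{-1},C]$.
\end{lemma}
\begin{proof}
Recall that $\la\nabla G^{ab},\nabla u_j\ra=h_{abj}+h_{baj}$, where $h_{abj}=\Hess u_a(\nabla u_b,\nabla u_j)$. On $\{|G-I|<\frac14\}$ we compute
\[
\Div W_k=w\big(\tfrac12G_{ab}G_{kj}-G_{ka}G_{bj}\big)(h_{abj}+h_{baj})=-w\,G_{ka}\tr\Hess u_a=0 .
\]
On $D:=B_{10r}(x)\cap\{|G-I|\ge\frac14\}$ we have $|\Div W_k|\le C|\nabla G|$. Cover $B_{10r}(x)$ by balls of radius $r^{2M}$ centred in it, with bounded overlap. By Proposition \ref{prop:mono}, the mean of $G$ on each ball is within $\frac18$ of $I$. So \eqref{eq:sobolev} gives $\mm(D)\le Cr^{2M}\int_U|\nabla G|$. Since $\nabla G\in L^2(U)$, the first claim follows.

As $\la W_k,\nabla u_i\ra=w\delta_{ik}$, we have $\partial_kf^\flat(a)=-\int f\la\nabla(\phi_s(u-a)),W_k\ra\,\d\mm$. The integrand is supported in $B_{10r}(x)$ by \eqref{eq:proper}. Integration by parts gives \eqref{eq:flat}; the factor $s^{-n}$ is absorbed because $M$ is arbitrary. For $f=1$ we find that $1^\flat$ is constant up to $O(r^M)$, and its integral over $\BB_{4r}$ is comparable to $r^n$.
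\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Since $1^\flat>0$ on $\BB_{4r}$,
\begin{equation}\label{eq:onto}
\text{every }a\in\BB_{4r}\text{ is within distance }r^4\text{ of }u(B_{10r}(x)).
\end{equation}
Fix $\tau\le\tau_0$. By \eqref{eq:onto}, Proposition \ref{prop:mono} and \eqref{eq:quadratic} apply with $M=4$ to every $a\in\BB_{4r}$.

Let $y,z\in B_r(x)$, put $\ell=\sfd_g(u(y),u(z))\le3r$, and let $c$ be a unit speed $g$-geodesic with $c(0)=u(y)$ and $c(\ell)=u(z)$. On $[-r,\ell+r]$ it stays in $\BB_{4r}$, and $|c'-e|\le Cr$ for $e:=c'(0)$. Put
\[
A(a,t):=\int H(e,e)\,\phi_t(u-a)\,\d\mm .
\]

\noindent\textsc{Step 1.} We claim that
\begin{equation}\label{eq:line}
\int_0^\ell A(c(\lambda),s)\,\d\lambda\ge-C\tau r^3 .
\end{equation}
The function $\psi(p)=\int_{|p|}^\infty\varrho\,\phi(\varrho)\,\d\varrho$ is smooth, is supported in $\BB_1$, and satisfies $t\partial_t\phi_t(p)=t^{-n}(\Delta\psi)(p/t)$. Let $t_0=\tau r/16$. Integrating by parts and using \eqref{eq:mu} and \eqref{eq:quadratic}, for $t\in[s,t_0]$ we get
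\[
t\,\partial_tA(a,t)=t^{2-n}\int\psi\Big(\frac{u-a}t\Big)\d\mu(e,e)+O(t^2+r^{2+2\gamma}).
\]
By \eqref{eq:H}, $A(a,t_0)=o(r^2)$ uniformly in $a$. Hence, for small $r$,
\begin{equation}\label{eq:potential}
A(a,s)\ge-C\tau r^2-C\int_s^{t_0}t^{2-n}\mu(e,e)(E_t(a))\,\frac{\d t}t .
\end{equation}

We estimate $\mu(e,e)$ near $a=c(\lambda)$ by the radial components of $\mu$ with respect to the two points $a^\pm=c(\lambda\pm3t)$. On $E_t(a)$ we have $t\le|u-a^\pm|\le5t$ and
\[
(u-a^-)-(u-a^+)=6t\,(e+O(r)).
\]
Since $\mu$ is nonnegative, it follows that $\mu(e,e)\le C(\mu_{a^+}+\mu_{a^-}+r^2\sigma)$ on $E_t(a)$. By \eqref{eq:morrey},
\[
t^{2-n}\mu(e,e)(E_t(c(\lambda)))\le CJ(c(\lambda+3t),t)+CJ(c(\lambda-3t),t)+Cr^4,
\]
where $J(a,t):=\int_{\{t\le|u-a|\le5t\}}|u-a|^{2-n}\,\d\mu_a$. By \eqref{eq:radial}, $\int_s^{t_0}J(a,t)\,\d t/t\le C\tau r^2$ for every $a\in\BB_{4r}$. Integrate first in $\lambda$, shifting the variable by $\pm3t$, and then in $t$:
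\[
\int_0^\ell\!\int_s^{t_0}t^{2-n}\mu(e,e)(E_t(c(\lambda)))\,\frac{\d t}t\,\d\lambda
\le C\int_{-r}^{\ell+r}\!\int_s^{t_0}J(c(\lambda),t)\,\frac{\d t}t\,\d\lambda+Cr^5\log\frac1r\le C\tau r^3 .
\]
With \eqref{eq:potential}, this proves \eqref{eq:line}.

\medskip\noindent\textsc{Step 2.} On $E_s(c(\lambda))\cap\{w>0\}$ we have
\[
G_{kj}\,c_k'(\lambda)c_j'(\lambda)=1-H(e,e)+O(s+r|H|+|H|^2).
\]
Also $|w-1|\le C(r+|H|)$. Therefore, on $E_s(c(\lambda))$,
\[
|c_k'(\lambda)W_k|=w\sqrt{G_{kj}c'_kc'_j}\le w-\tfrac12H(e,e)+C(s+r|H|+|H|^2).
\]
Apply Lemma \ref{lem:piola} to $f=\sfd(y,\cdot)$, and use \eqref{eq:morrey}. We obtain
\[
\frac{\d}{\d\lambda}f^\flat(c(\lambda))\le c_r-\tfrac12A(c(\lambda),s)+Cr^{2+2\gamma}.
\]
The inclusion in \eqref{eq:morrey} gives $f^\flat(u(y))\le Cs$ and $f^\flat(u(z))\ge c_r\sfd(y,z)-Cs$. Integrating in $\lambda$ and using \eqref{eq:line}, we conclude that
\[
\sfd(y,z)\le\ell+C\tau r^3
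\]
for all $y,z\in B_r(x)$, once $r$ is small in terms of $\tau$. Together with Definition \ref{def:osc}(ii), this is the uniform estimate.

By this estimate and \eqref{eq:onto}, the Hausdorff distance between $u(B_r(x))$ and $B_r^g(0)$ is $o(r^3)$. The Gromov-Hausdorff estimate follows.

\medskip\noindent\textsc{Step 3.} It remains to identify the measure. By Lemma \ref{lem:piola}, the gradient of $u_*(w\mm)$ has mass $O(r^M)$ in $\BB_r$. By \eqref{eq:H} and Definition \ref{def:osc}(i),
\[
|u_*(w\mm)-e^{-V}\mathcal L^n|(\BB_r)=o(r^{n+2}).
\]
So the mean oscillation of $e^{-V}$ on $\BB_r$ is $o(r^2)$, which means that $V=V(0)+O(|p|^3)$. Finally $V(0)=0$ by Theorem \ref{thm:volume}. Thus $\nn$ can be replaced by ${\rm vol}_g$.
\end{proof}

\begin{corollary}[Alexandrov spaces]
Let $\X$ be an $n$-dimensional Alexandrov space with curvature at least $k$. For $\mathcal H^n$-a.e.\ $x$ there is a smooth Riemannian metric $g$ on $\R^n$ with $\sfd_{\rm GH}(B_r(x),B^g_r(0))=o(r^3)$, whose curvature tensor $R_x$ at $0$ has all sectional curvatures at least $k$.
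\end{corollary}
\begin{proof}
The space $(\X,\sfd,\mathcal H^n)$ is $\RCD((n-1)k,n)$ \cite{Pet,ZZ}, so Theorem \ref{thm:uniform} applies. Let $v_1,v_2,v_3$ be unit vectors at mutual angles $2\pi/3$ in a plane of sectional curvature $\kappa$. By Theorem \ref{thm:uniform}, \eqref{eq:onto} and \eqref{eq:riemann}, there are $y_i\in\X$ with
\[
\sfd(x,y_i)=r+o(r^3),\qquad\sfd^2(y_i,y_j)=3r^2-\tfrac\kappa4r^4+o(r^4)\quad(i\ne j).
\]
If $\kappa<k$, then for small $r$ the three $k$-comparison angles at $x$ all exceed $2\pi/3$. This contradicts the curvature bound.
\end{proof}

\end{document}
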